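\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,hyperref}
\newtheorem{Def}{Definition}
\newtheorem{The}{Theorem}
\newtheorem{Lem}{Lemma}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Div}{\operatorname{Div}}
\newcommand{\RR}{\mathcal R}
\newcommand{\PP}{\mathcal P}
\newcommand{\KK}{\mathcal K}
\newcommand{\FF}{\mathcal F}
\newcommand{\DD}{\mathsf D}
\newcommand{\pf}{\noindent{\bf Proof:} }
\newcommand{\qed}{\hfill$\square$\medskip}

\begin{document}

\begin{center}
{\Large\bf Solutions of the Einstein-Maxwell Equations\\[5pt]
with Prescribed Radiation and Prescribed Memory}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent{\bf Abstract:}
We prove that the gravitational and electromagnetic radiation of a solution of the Einstein-Maxwell (EM) equations in $3+1$ dimensions can be prescribed on the whole of future null infinity. The radiation may be arbitrarily large and need only decay like $|u|^{-a}$, $a>1$, in retarded time. In Theorem \ref{T1} we construct from it a future geodesically complete spacetime with a complete asymptotically flat Cauchy surface. The result includes the Einstein vacuum (EV) equations. The starting point is the balance law behind the memory formula of Christodoulou and of Bieri, Chen and Yau. In Theorem \ref{T2} we prove a converse of that formula: radiation that obeys it, has no electromagnetic memory and decays with $a>\frac32$ comes from strongly asymptotically flat initial data. In Section \ref{wave} we show that every smooth trace-free symmetric tensor on the sphere is the memory of a vacuum spacetime. In particular, finite memory of purely magnetic parity occurs in the nonlinear theory. We also obtain radiating spacetimes with no memory at all.

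\tableofcontents

\section{Introduction and Main Results}

In this paper we reverse the usual radiation problem. We fix the waves at future null infinity and look for a spacetime that emits them. We show that there is one whenever the waves decay at an integrable rate, and we draw the consequences for the memory effect.

Since Bondi, van der Burg and Metzner \cite{BBM} and Sachs \cite{Sa}, the news tensor $N$ has been regarded as the free datum of the gravitational field at null infinity. Van der Burg \cite{vdB} added the electromagnetic radiation field $E$, and Ashtekar \cite{As} based the radiative phase space on the news. These works concern the asymptotic structure. They do not decide whether a pair $(N,E)$, given for all retarded times, belongs to an actual spacetime with regular asymptotically flat initial data. In the language of scattering theory, this is the question of the existence of the wave operator.

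Several parts of this question have been answered. Friedrich \cite{Fr} formulated it for the conformal field equations. K\'ann\'ar \cite{Ka} and Hilditch, Valiente Kroon and Zhao \cite{HVZ} solved the characteristic problem near a compact piece of null infinity. Chru\'sciel and Paetz \cite{CP} obtained solutions near timelike infinity for radiation that is conformally smooth there. Mars and S\'anchez-P\'erez \cite{MS} analyzed the expansion at null infinity to all orders. Dafermos, Holzegel and Rodnianski \cite{DHR} built black hole spacetimes from exponentially decaying scattering data. Kadar and Kehrberger \cite{KK} developed a scattering theory, which covers the EV equations in harmonic gauge, in a neighborhood of spacelike infinity. Global constructions are due to Wang \cite{Wa} for small EV data in at least four space dimensions, and to Lindblad and Schlue \cite{LS} and Yu \cite{Yu} for model equations in three. We know of no earlier global construction for the Einstein equations in three space dimensions that allows slow decay at both ends of null infinity, even for small data.

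In the forward direction, Christodoulou and Klainerman \cite{CK} and Zipser \cite{Zi} described null infinity for strongly asymptotically flat EV and EM data. Christodoulou \cite{Ch} found that the radiation of such a vacuum spacetime obeys a nonlinear constraint, the memory formula. Bieri, Chen and Yau \cite{BCY} showed that the electromagnetic flux enters this formula at the same order as the gravitational flux. In our normalization, put
\begin{equation}\label{DF}
D=\int_{-\infty}^{\infty}N\,du,\qquad
\FF=\int_{-\infty}^{\infty}\Big(\tfrac18|N|^2+|E|^2\Big)du .
\end{equation}
Thus $D$ is the memory and $\FF/4\pi$ is the energy radiated per unit solid angle. Their formula is the system on $S^2$
\begin{equation}\label{mem}
\dv D=4\nabla\Phi,\qquad \Delta\Phi=\FF-\bar\FF ,
\end{equation}
where a bar denotes the mean. It forces $D$ to be of electric parity. Whether magnetic parity can occur was examined by Winicour \cite{Wi}. Bieri found only electric memory in the classes of \cite{B1,B3}, and a divergent magnetic memory for slowly decaying data \cite{B2}. Satishchandran and Wald \cite{SW} gave examples of finite magnetic memory in the linearized theory.

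Our main results are the following. Theorem \ref{T1} realizes every pair $(N,E)$ that decays like $|u|^{-a}$ with $a>1$. No smallness and no compatibility condition is needed. Theorem \ref{T2} shows that if (\ref{mem})  holds and $\int E\,du=0$, then the initial data are Schwarzschildean to leading order. For $a>\frac32$ they have the fall-off of \cite{CK,Zi}. Theorem \ref{T3} then shows that the memory itself can be prescribed.

The idea we take from \cite{Ch,BCY} is that both fluxes feed a single balance law for the mass aspect, which is tied to the shear by a Hodge system on the sphere. We use this law as a definition, integrating it from $u=+\infty$, where no mass is left. It is the only equation of order $r^{-2}$ that remains to be solved, and what is left over decays fast enough to be removed by iteration. The same law tells us the field at $u=-\infty$, and (\ref{mem}) says that this field is a supertranslated Schwarzschild field.

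Correcting an approximate solution backwards in time is the strategy of \cite{DHR,LS,Yu}. The triangular structure that we use is the weak null condition of Lindblad and Rodnianski \cite{LR}. Our weights and rescaled metric are close to those of Hintz and Vasy \cite{HV}, and the pointwise treatment of the wave operator follows John \cite{Jo}. We do not treat $a\le1$, where the memory may be infinite. We make no claim about the past of the Cauchy surface or about smoothness of the conformal boundary.

We set $G=c=1$ and write the EM equations for a metric $g$ and a field $F=d\mathcal A$ as
\begin{equation}\label{EM}
R_{\mu\nu}=2\,\mathsf T_{\mu\nu},\qquad \nabla^\mu F_{\mu\nu}=0,\qquad
\mathsf T_{\mu\nu}=F_{\mu\rho}F_\nu{}^\rho-\tfrac14g_{\mu\nu}F_{\rho\sigma}F^{\rho\sigma}.
\end{equation}
On $\mathbb R^{1+3}$ we use the Minkowski metric $\eta$, its wave operator $\Box$, and
\[
r=|x|,\quad \omega=x/r,\quad u=t-r,\quad v=t+r,\quad \ell=du,\quad \langle u\rangle=\sqrt{1+u^2}.
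\]
Tensors on $\mathbb R^{1+3}$ are identified with their Cartesian components. The symbols $\dv$, $\Delta$, and $\nabla$ without a spacetime index refer to the unit sphere $(S^2,\gamma)$. A $u$-dependent tensor on $S^2$ is viewed as a tangential Cartesian tensor whose components depend only on $(u,\omega)$. We write $e_A$ for Euclidean unit vectors tangent to the spheres. On a spacelike slice, $O_\infty(r^{-p})$ means that derivatives of order $j$ are $O(r^{-p-j})$ for all $j$.

\begin{Def}
Radiation data of order $a$ consist of a symmetric trace-free 2-tensor $N(u,\cdot)$ and a 1-form $E(u,\cdot)$ on $S^2$, smooth on $\mathbb R\times S^2$, with
\[
|\partial_u^k\nabla^jN|+|\partial_u^k\nabla^jE|\le C_{jk}\langle u\rangle^{-a-k}\qquad\text{for all }j,k\ge0 .
\]
\end{Def}
Lowering $a$ if necessary, we assume $1<a\le2$ throughout.

\begin{Def}
Initial data $(\bar g,k,F)$ are strongly asymptotically flat with mass $M$ if, in suitable coordinates near infinity, $\bar g=(1+2M/r)\delta+o_4(r^{-3/2})$ and $k,F=o_3(r^{-5/2})$. These are the conditions of \cite{CK,Zi}.
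\end{Def}

\section{Null Asymptotics}

\subsection{Mass Aspect and Statement of the Theorems}

Given radiation data, define
\begin{gather}
C=-\int_u^\infty N\,du',\qquad \alpha=-\int_u^\infty E\,du',\nonumber\\
m=\tfrac14\dv\dv C+\int_u^\infty\Big(\tfrac18|N|^2+|E|^2\Big)du' .\label{m}
\end{gather}
So the mass aspect $m$ vanishes at $u=+\infty$ and satisfies the balance law
\begin{equation}\label{bal}
\partial_um=\tfrac14\dv\dv N-\tfrac18|N|^2-|E|^2 .
\end{equation}
With $W=\frac12\dv C$ and $\mu=m+\frac14C\cdot N$, put $\Theta=(H,K)$, where
\begin{equation}\label{Theta}
H=2\mu\,\ell\otimes\ell+\ell\otimes W+W\otimes\ell+C,\qquad K=(\dv\alpha)\,\ell+\alpha .
\end{equation}
Then $\eta+r^{-1}H$ is the leading part of a Bondi metric. The term $\frac14C\cdot N$ appears because $r$ is not exactly the area radius. Note that $\partial_u\Theta$ satisfies the bounds of Definition 1. Hence $\Theta=O(\langle u\rangle^{1-a})$ for $u\ge0$, and $\Theta=\Theta^-+O(\langle u\rangle^{1-a})$ for $u\le0$, where $\Theta^-=(H^-,K^-)$ depends only on $\omega$.

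\begin{The}\label{T1}
Let $(N,E)$ be radiation data of order $a>1$. There are a number $T$ and a smooth solution $(g,F=d\mathcal A)$ of (\ref{EM}) on $\{t\ge T\}\subset\mathbb R^{1+3}$ with the following properties.
\begin{enumerate}
\item The slice $\{t=T\}\cong\mathbb R^3$ is a complete spacelike Cauchy surface, on which $\bar g-\delta=O_\infty(r^{-1})$ and $k,F=O_\infty(r^{-2})$.
\item Every causal geodesic is future complete, and $|g-\eta|+|F|=O(t^{-1})$.
\item As $r\to\infty$ with $u$ bounded,
\[
g=\eta+r^{-1}H+O(r^{-(1+a)/2}),\qquad \mathcal A=r^{-1}K+O(r^{-(1+a)/2}),
\]
and these expansions may be differentiated with $\partial_u$, $r\partial_r$ and $\nabla$. In particular
\begin{equation}\label{lim}
r\,R(\partial_t,e_A,\partial_t,e_B)\to-\tfrac12\partial_uN_{AB},\qquad r\,F(\partial_t,e_A)\to E_A .
\end{equation}
\end{enumerate}
If $E=0$, then $F=0$.
\end{The}

\begin{The}\label{T2}
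Suppose in addition that (\ref{mem}) holds and $\int E\,du=0$. Let $1<b<a$. Then the solution in Theorem \ref{T1} can be chosen to lie in the future development of complete initial data on $\mathbb R^3$ with
\[
\bar g=\Big(1+\frac{2M}r\Big)\delta+O_\infty(r^{-b}),\qquad k,F=O_\infty(r^{-1-b}),\qquad M=\bar\FF .
\]
This development is future causally geodesically complete. If $a>\frac32$, the data can be taken strongly asymptotically flat.
\end{The}

We prove both theorems together. We take $b=1$ for Theorem \ref{T1} and the given $b$ for Theorem \ref{T2}, and we fix
\[
\sigma=\frac{a-b}{10}\le\frac1{10},\qquad c_0=b+5\sigma=a-5\sigma .
\]

\subsection{Weights}

Define coordinates $s\in\mathbb R$ and $q\ge0$ by $u=\sinh(s-q)$ and $v=\sinh(s+q)$, that is,
\[
t=\sinh s\cosh q,\qquad r=\cosh s\sinh q .
\]
We work in $\RR=\{s\ge-1\}$ and in its subsets $\RR_T=\{t+\frac12\langle r\rangle\ge T\}$, $T\ge0$. All of these are future sets for $\eta$. Put
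\[
\rho=\sqrt{1+t^2+r^2},\quad \tau=\langle u\rangle,\quad \tau_\pm=1+\max(\pm u,0),\quad y=\frac\tau\rho,\quad z=\frac{\tau_-}\rho .
\]
On $\RR$ we have
\begin{equation}\label{comp}
\langle v\rangle\sim\rho,\qquad \tau\sim\tau_+\tau_-,\qquad \rho^{-1}\le z\lesssim y\lesssim1,\qquad z^2\lesssim e^{-2s}\lesssim z .
\end{equation}
So $y$ tends to zero at null infinity, and $z$ tends to zero at null and timelike infinity. We call $\{r\ge\rho/5\}$ the wave zone. Outside it, $\tau\sim\tau_+\sim\rho$. Fix a smooth function $\chi$ of $r/\rho$ that equals $1$ in the wave zone and $0$ for $r\le\rho/10$. Fix also a smooth $\theta$ with $\theta=0$ on $(-\infty,1]$ and $\theta=1$ on $[2,\infty)$.

Let $Z$ range over the translations, rotations, boosts and the scaling field of Minkowski space. For a weight $w>0$, let $S(w)$ be the space of smooth $\phi$ with $|Z^I\phi|\le C_Iw$ for all $I$. On the support of $\chi$, the fields $Z$ span the same module over $S(1)$ as $\tau\partial_u$, $\langle v\rangle\partial_v$ and the rotations, taken in the coordinates $(u,v,\omega)$. For $\phi\in S(w)$ this gives the familiar bounds
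\begin{equation}\label{der}
\partial\phi\in S(w/\tau),\qquad \chi\,(\partial_\mu\phi-\ell_\mu\partial_t\phi)\in S(w/\rho),\qquad \Box\phi\in S(w/\rho\tau).
\end{equation}

We decompose covariant tensors of rank at most two with respect to $du$, $dv$ and the directions tangent to the spheres. A component has \emph{type} $j$ if its number of factors $du$ minus its number of factors $dv$ is $j$. So $-2\le j\le2$. The projection $\Pi_j$ onto type $j$ depends only on $\omega$. By (\ref{Theta}), $\Theta$ has only components of type $j\ge0$.

\begin{Def}
For $c>b$ let $w_c=z^c\tau_-^{-b}\tau_+^{-5\sigma}$. The space $X^c$ consists of the tensors $\phi\in S(w_c)$ with
\[
\chi\Pi_j\phi\in S\big(y^{(2-j)\sigma}w_c\big)\qquad\text{for all }j .
\]
The space $Y^c$ is defined in the same way with all weights divided by $\rho\tau$.
\end{Def}
Note that $w_c\lesssim\rho^{-b}$. Moreover $S(w_{c+4\sigma})\subset X^c$, because $z\lesssim y$.

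\subsection{The Approximate Solution}

Let
\[
\phi_0=(g_0-\eta,\mathcal A_0)=\theta(\rho/R_0)\,\chi\,r^{-1}\Theta\ \in S(\rho^{-1}),
\]
with $R_0$ so large that $g_0$ is close to $\eta$. Let $\mathcal E_0$ be the error of $(g_0,\mathcal A_0)$ in (\ref{EM}), that is, the pair $(R_{\mu\nu}-2\mathsf T_{\mu\nu},\nabla^\mu F_{\mu\nu})$.

\begin{Lem}\label{L1}
We have $\mathcal E_0\in Y^{c_0}$.
\end{Lem}
\pf Compact sets play no role. Outside the wave zone $\phi_0\in S(\rho^{-a})$, so $\mathcal E_0\in S(\rho^{-2-a})$. In the wave zone we expand in powers of $1/r$. A term with $n$ factors $\phi_0$, in which $i$ of the two derivatives act as $\ell\,\partial_u$, is of order $r^{-n-2+i}$.

Consider first $n=1$. We have $\Box(r^{-1}\Theta)=r^{-3}\Delta\Theta$ componentwise, and $\operatorname{tr}_\eta H=0$. Write $\Div$ for the Minkowski divergence. We use $\Div\ell=-2/r$, $\ell^\sharp=-\partial_t-\partial_r$, and $\partial_X\ell=-X^\flat/r$ for tangential $X$. This gives
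\begin{align*}
\Div(r^{-1}H)&=r^{-2}\big((\dv W-2\mu)\ell+\dv C-2W\big)=r^{-2}\big(\tfrac12\dv\dv C-2\mu\big)\ell,\\
\Div(r^{-1}K)&=r^{-2}(\dv\alpha-\dv\alpha)=0 .
\end{align*}
The linearized Ricci tensor of a trace-free $h$ is $\partial_{(\mu}(\Div h)_{\nu)}-\frac12\Box h_{\mu\nu}$. So the linear part of $\mathcal E_0$ is
\[
r^{-2}\Big(\big(\tfrac12\dv\dv N-2\partial_u\mu\big)\ell\otimes\ell,\ 0\Big)+r^{-3}\mathcal L\Theta ,
\]
where $\mathcal L$ is a linear differential operator in $\omega$ alone.

The only other terms of order $r^{-2}$ have $n=i=2$. They are contractions of $\ell\otimes\ell$ with two factors of type $\ge0$, and so have type $\ge2$. Hence they occur only in the $\ell\otimes\ell$ component of the Einstein equation, and they involve only $C$ and $\alpha$. We can read them off from a plane wave. For $-du\,dv+G_{AB}(u)dx^Adx^B$ one has
\[
R_{uu}=-\tfrac12\operatorname{tr}(G^{-1}G'')+\tfrac14\operatorname{tr}(G^{-1}G'G^{-1}G').
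\]
Including $-2\mathsf T_{uu}$, the quadratic contribution is $r^{-2}(\frac12C\cdot\partial_uN+\frac14|N|^2-2|E|^2)$. The total coefficient of $r^{-2}\ell\otimes\ell$ is therefore
\[
\tfrac12\dv\dv N-2\partial_um-\tfrac14|N|^2-2|E|^2 ,
\]
which vanishes by the balance law (\ref{bal}).

Each remaining nonlinear term either lies in $S(\rho^{-4})$, or contains a $u$-derivative of $\Theta$ and lies in $S(\rho^{-3}\tau^{-a})$. Since $a\le2$, we obtain
\[
\mathcal E_0\in S(\rho^{-3}\tau^{1-a})\ \text{ for }u\ge0,\qquad
\mathcal E_0-r^{-3}\mathcal L\Theta^-\in S(\rho^{-3}\tau^{1-a})\ \text{ for }u\le0 .
\]

Under the hypotheses of Theorem \ref{T2} we have $\mathcal L\Theta^-=0$. Indeed, $K^-=0$ because $\int E\,du=0$. By (\ref{m}) and (\ref{mem}),
\[
m(-\infty)=\FF-\tfrac14\dv\dv D=\bar\FF=M .
\]
Since $\dv D$ is a gradient, $C(-\infty)=-D=-2\hat\nabla^2f$ for a smooth function $f$, where $\hat\nabla^2$ is the trace-free Hessian. Let
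\[
V=f\partial_t+\tfrac12\Delta f\,(\partial_t+\partial_r)-r^{-1}\nabla^Af\,\partial_A ,
\]
where $\partial_A$ refers to coordinates $x^A$ on $S^2$. This is the generator of a supertranslation. A direct computation gives $\mathcal L_V\eta=-du\,d(\Delta+2)f-2r\,\hat\nabla^2_{AB}f\,dx^Adx^B$. Also $\dv(2\hat\nabla^2f)=d(\Delta+2)f$. Hence
\begin{equation}\label{Hminus}
r^{-1}H^-=\frac{2M}r\,du^2+\mathcal L_V\eta .
\end{equation}
The right side solves the linearized vacuum equations, so $\mathcal L\Theta^-=0$.

In both cases, then, $\rho\tau\,\mathcal E_0\in S(y^2\tau_+^{-a}\tau_-^{-b})$. This weight is bounded by a multiple of $y^{4\sigma}w_{c_0}$, because $c_0+5\sigma=a\le2$. \qed

\section{Construction of the Spacetimes}

\subsection{The Flat Wave Equation}

\begin{Lem}\label{L2}
For $c>b$, the map $\Box:X^c\to Y^c$ is a bijection. This holds on $\RR$ and on each $\RR_T$.
\end{Lem}
\pf We first show that $\Box:S(w)\to S(w/\rho\tau)$ is bijective for
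\[
w=\rho^{-c}\tau_-^{c-b}\tau_+^{-d},\qquad c>b\ge1,\quad d>0 .
\]
Suppose $\phi\in S(w)$ and $\Box\phi=0$. Along the future light cone of a fixed point, $u$ is bounded and $|\phi|+|\partial\phi|\lesssim t^{-c}$. Kirchhoff's formula with data at time $t$ bounds the value at the vertex by $O(t^{1-c})$. So $\phi=0$.

Next let $f\in S(w/\rho\tau)$, and let $\phi$ be the advanced solution of $\Box\phi=f$. The advanced kernel has a fixed sign and $w$ is radial. Comparison with the radial solution gives
\[
|\phi|\lesssim\frac1r\int_u^vdu'\int_v^\infty\frac{r'w'}{\rho'\tau'}\,dv'
\lesssim\frac{\rho^{1-c}}r\int_u^v\big(\tau^{-1}\tau_-^{c-b}\tau_+^{-d}\big)(u')\,du' .
\]
In the wave zone the last integral is $O(\tau_-^{c-b}\tau_+^{-d})$. Elsewhere it is $O(r\rho^{-1-d})$. Thus $|\phi|\lesssim w$. Each $[\Box,Z]$ is a constant multiple of $\Box$, so the same bound holds for $Z^I\phi$. To justify the differentiation, apply the argument to $(1-\theta(\rho/n))f$ and let $n\to\infty$.

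All the weights $y^{(2-j)\sigma}w_c$ have the above form, with $d=(3+j)\sigma>0$. For $\phi\in S(w_c)$ we have
\[
[\Box,\chi\Pi_j]\phi\in S(\rho^{-2}w_c)\subset S(y^{4\sigma}w_c/\rho\tau).
\]
Indeed, in the wave zone the commutator contains only angular derivatives, and elsewhere $\tau\sim\rho$. Together with (\ref{der}), this shows that $\Box$ maps $X^c$ to $Y^c$.

Conversely, let $f\in Y^c$, and let $\phi\in S(w_c)$ solve $\Box\phi=f$. Then $\Box(\chi\Pi_j\phi)\in S(y^{(2-j)\sigma}w_c/\rho\tau)$. Existence for the stronger weight and uniqueness for $w_c$ give $\chi\Pi_j\phi\in S(y^{(2-j)\sigma}w_c)$. \qed

\subsection{The Reduced Equations to Infinite Order}

We look for $g=g_0+h$ and $\mathcal A=\mathcal A_0+\mathcal B$, and write $\phi=(h,\mathcal B)$. Let $\Gamma^0$ and $\nabla^0$ belong to $g_0$. We use the standard background gauge, in which the quantities
\[
\Upsilon_\mu=g_{\mu\nu}g^{\alpha\beta}(\Gamma-\Gamma^0)^\nu_{\alpha\beta},\qquad
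\Lambda=g^{\alpha\beta}\nabla^0_\alpha\mathcal B_\beta
\]
are to vanish. The reduced operator is
\[
\PP(\phi)=\Big(-2\big(R_{\mu\nu}-2\mathsf T_{\mu\nu}-\nabla_{(\mu}\Upsilon_{\nu)}\big),\ \ \nabla^\mu F_{\mu\nu}+\partial_\nu\Lambda\Big).
\]
Its principal part is $g^{\alpha\beta}\partial_\alpha\partial_\beta\phi$, and $\PP(0)\in Y^{c_0}$ by Lemma \ref{L1}.

\begin{Def}
A linear operator $\KK$ is admissible if $\KK\psi$ is a finite sum of terms
\[
Q\cdot\partial^{i_1}\beta_1\cdots\partial^{i_n}\beta_n\,\partial^i\psi,\qquad n\ge1,\quad i_1+\dots+i_n+i=2 ,
\]
of the following kind. Each $\beta_k$ is $\phi_0$ or an element of $S(w_{c_0})$, and $Q\in S(1)$. The terms with $n=1$ and $\beta_1=\phi_0$ add up to a Lorentz invariant bilinear expression in $\phi_0$ and $\psi$ with constant coefficients.
\end{Def}
Every term of $\PP$ contains exactly two derivatives, and $\PP$ is Lorentz covariant as a function of $(\phi_0,\phi)$. So Taylor's theorem gives, for uniformly small $\phi,\phi'\in S(w_{c_0})$,
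\begin{equation}\label{diff}
\PP(\phi)-\PP(\phi')=(\Box+\KK)(\phi-\phi')\qquad\text{with $\KK$ admissible.}
\end{equation}

\begin{Lem}\label{L3}
An admissible operator maps $X^c$ to $Y^{c+\sigma}$ for every $c>b$.
\end{Lem}
\pf Let $\psi\in X^c$. Since $\rho^{-\sigma}\le z^\sigma$, it suffices to gain a factor $\rho^{-\sigma}$ over the weights of $Y^c$. Call a term harmless if it lies in $S(\rho^{-\sigma}y^{4\sigma}w_c/\rho\tau)$.

A term with a factor from $S(w_{c_0})$ lies in $S(\tau^{-2}w_{c_0}w_c)$. Now $\tau^{-2}=y^{-1}/\rho\tau$. Since $c_0\ge1+5\sigma$ and $b\ge\sigma$,
\begin{equation}\label{small}
y^{-1}w_{c_0}\lesssim y^{4\sigma}z^\sigma\tau_-^{-b}\le y^{4\sigma}\rho^{-\sigma}.
\end{equation}
So such a term is harmless. Every element of $S(\rho^{-1}w_c/\rho\tau)$ is harmless too, because $y\ge\rho^{-1}$ and $5\sigma\le1$. This covers the terms with two factors $\phi_0$, and the bilinear terms outside the wave zone. By (\ref{der}), it also covers the error made in the wave zone when each $\partial_\mu$ in a bilinear term is replaced by $\ell_\mu\partial_t$.

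What remains is a Lorentz invariant contraction of $\ell\otimes\ell\otimes\partial_t^i\phi_0\otimes\partial_t^{2-i}\psi$. Invariance under the boosts that rescale $du$ and $dv$ shows that types add in such a contraction. As $\phi_0$ has type $\ge0$, the component of type $j$ involves only components of $\psi$ of type at most $j-2$. It therefore lies in the space with weight
\[
\rho^{-1}\tau^{-2}y^{(4-j)\sigma}w_c=\tau^{2\sigma-1}\rho^{-2\sigma}\cdot y^{(2-j)\sigma}w_c/\rho\tau .
\]
The first factor is at most $\rho^{-\sigma}$. \qed

\begin{Lem}\label{L4}
There is a uniformly small $\phi^\infty\in X^{c_0}$ on $\RR$ with $\PP(\phi^\infty)\in Y^c$ for every $c$.
\end{Lem}
\pf Put $c_n=c_0+n\sigma$ and $\phi^{(0)}=0$. Suppose that $\phi^{(n)}\in X^{c_0}$ and $\PP(\phi^{(n)})\in Y^{c_n}$. By Lemma \ref{L2} there is $\psi_n\in X^{c_n}$ with $\Box\psi_n=-\PP(\phi^{(n)})$. We cut $\psi_n$ off on a large compact set, so that $|\psi_n|\le2^{-n}\epsilon$ for a fixed small $\epsilon$. This changes the equation only by a compactly supported term. By (\ref{diff}) and Lemma \ref{L3}, $\phi^{(n+1)}=\phi^{(n)}+\psi_n$ satisfies $\PP(\phi^{(n+1)})\in Y^{c_{n+1}}$.

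Now let $\phi^\infty=\sum_n\theta(s-s_n)\psi_n$. The cutoffs are bounded in $S(1)$ uniformly in $s_n$, and $z\lesssim e^{-s_n}$ on their supports. So we can choose $s_n\to\infty$ such that, for $n\ge1$, the first $n$ seminorms of $\theta(s-s_n)\psi_n$ in $X^{c_{n-1}}$ are at most $2^{-n}$.

On the support of $1-\theta(s-s_n)$, the weight $z$ is bounded below. Hence $(1-\theta(s-s_n))\psi_n$ lies in every $X^c$. It follows that $\phi^\infty-\phi^{(n)}\in X^{c_n}$ for all $n$. By (\ref{diff}) and Lemmas \ref{L2} and \ref{L3}, $\PP(\phi^\infty)\in Y^{c_n}$ for all $n$. \qed

\subsection{Removing the Remaining Error}

The error now decays faster than every exponential in $s$. It can be removed by an energy estimate that ignores the signs of all lower order terms.

Let $\Omega^2=\langle u\rangle\langle v\rangle\sim\rho\tau$ and $\hat y=\Omega^2/\rho^2\sim y$. Both functions are smooth. We have
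\[
\tilde\eta:=\Omega^{-2}\eta=-ds^2+dq^2+\tilde r^2\gamma,\qquad \tilde r^{-2}=\cosh^{-2}s+\sinh^{-2}q .
\]
Let $\DD$ be the connection of the Riemannian metric $\mathsf e=ds^2+dq^2+\tilde r^2\gamma$. For bounded $q$, this metric is smooth in the coordinates $(s,q\omega)$, uniformly in $s$. For $q\ge1$ we have $\tilde r\sim y^{-1/2}$, and all derivatives of $\log\tilde r$ are bounded. So $\mathsf e$ and the slices $\Sigma_s$ of constant $s$ have uniformly bounded geometry, and the Sobolev inequalities hold uniformly on $\Sigma_s$. We call a tensor \emph{uniform} if it and all its $\DD$-derivatives are bounded.

In the wave zone, $\tau\partial_u$, $\langle v\rangle\partial_v$ and $\Omega e_A$ are orthogonal for $\mathsf e$ and have constant length. Elsewhere the fields $\rho\partial_\mu$ form a uniform frame. This has three consequences.

\begin{enumerate}
\item[(a)] If $\phi\in S(w)$, then $|\DD^k\phi|\lesssim w$. Conversely, $|Z^I\phi|\lesssim y^{-|I|/2}\sum_{k\le|I|}|\DD^k\phi|$.
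\item[(b)] The fields $\Omega^2\rho^{-1}\partial_\mu$ are uniform, and $\Omega^2\Box$ has uniform coefficients. So does $\Omega^2\KK$ for admissible $\KK$. Indeed, two derivatives cost $\tau^{-2}$, each $\beta_k$ lies in $S(y)$, and $\Omega^2\tau^{-2}y\sim1$.
\item[(c)] For $g=g_0+h$ close to $\eta$,
\begin{equation}\label{princ}
|\Omega^2g^{-1}-\tilde\eta^{-1}|_{\mathsf e}\lesssim\rho^{-1}+y^{-1}|h| .
\end{equation}
\end{enumerate}
To see (c), write $g^{-1}-\eta^{-1}=-(g_0-\eta)^\sharp+O(\rho^{-2}+|h|)$. After multiplication by $\Omega^2$, a contravariant 2-tensor of Cartesian size one has $\mathsf e$-size $O(y^{-1})$. This handles the second term. The first term is built from $\ell^\sharp$ and $e_A$, whose $\mathsf e$-lengths are $O(\Omega^{-1})$, with coefficients $O(\rho^{-1})$.

\begin{Lem}\label{L5}
For large $T$ there is $\phi\in X^{c_0}$ with $\PP(\phi)=0$ on $\RR_T$.
\end{Lem}
\pf For large $R$, let $\PP_R$ be the reduced operator with $\theta(\rho/R)\phi_0$ in place of $\phi_0$. Put $\phi_R=\theta(\rho/R)\phi^\infty$. We solve on $\RR$ the equation
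\begin{equation}\label{xi}
\rho^2\big(\PP_R(\phi_R+\hat y\xi)-\PP_R(\phi_R)\big)=f,\qquad f:=-\rho^2\theta(\rho/2R)\,\PP(\phi^\infty).
\end{equation}
By (b), it has the form
\[
G^{\mu\nu}(p,\xi)\,\DD_\mu\DD_\nu\xi+B(p,\xi,\DD\xi)=f,\qquad B(p,0,0)=0 .
\]
For small $\xi$ and $\DD\xi$, the functions $G$ and $B$ are bounded with all derivatives, uniformly in $p\in\RR$ and in $R$. By (\ref{princ}) and (\ref{small}), $|G-\tilde\eta^{-1}|\lesssim R^{-\sigma}+|\xi|$. So $s$ is a uniform time function for $G$.

By Lemma \ref{L4}, (\ref{comp}) and (a),
\begin{equation}\label{fb}
|\DD^kf|\le C_{k,n}\,e^{-ns}\rho^{-b}\qquad\text{for all }k,n .
\end{equation}
The support of $f$ lies in $\{\rho\ge2R\}$. Also $\rho\gtrsim e^q$ and $\tilde r\le\cosh s$. Therefore
\[
\|f\|_k(s):=\sum_{i\le k}\|\DD^if\|_{L^2(\Sigma_s)}\le C'_{k,n}R^{-1/2}e^{-ns}.
\]

Replace $f$ by the compactly supported $f_j=(1-\theta(\rho/j))f$, which obeys the same bounds. Solve towards the past, with zero data on a slice beyond the support of $f_j$. We use the usual local existence and continuation theory for quasilinear wave systems \cite{Ri}. Let $\xi_j$ be the solution. For $k\ge4$, the energy estimate with multiplier $\partial_s$, after commuting with $\DD^k$, reads
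\[
\|\xi_j\|_{k+1}(s)\le C_k\int_s^\infty\big(\|\xi_j\|_{k+1}+\|f_j\|_k\big)(s')\,ds' .
\]
It holds as long as $\|\xi_j\|_5$ stays below a fixed small number. The constant $C_4$ does not depend on $R$ or $j$. For $k>4$, $C_k$ depends also on a bound for $\|\xi_j\|_k$. Gronwall's inequality gives
\begin{equation}\label{gron}
\|\xi_j\|_{k+1}(s)\le C_k\int_s^\infty e^{C_k(s'-s)}\|f_j\|_k(s')\,ds' .
\end{equation}
For $k=4$ the right side is $O(R^{-1/2})$. So for large $R$ the smallness persists, and $\xi_j$ exists on all of $\RR$. By induction on $k$, all the norms (\ref{gron}) are bounded independently of $j$.

We may now regard the equation as linear in $\xi_j$, with uniform coefficients. Then (\ref{gron}) also holds with the weight
\[
\lambda=\frac{\rho^b}{\cosh(\langle q\rangle-q_1)}
\]
inserted in all the norms. The constants are independent of $q_1\ge1$, since the derivatives of $\log\lambda$ are bounded independently of $q_1$. By (\ref{fb}), the weighted norms of $f_j$ are $O(e^{-ns})$ for every $n$, uniformly in $q_1$. Sobolev's inequality near $\langle q\rangle=q_1$ gives $|\DD^k\xi_j|\le C''_{k,n}e^{-ns}\rho^{-b}$.

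A subsequence converges locally smoothly to a solution $\xi$ of (\ref{xi}) with the same bounds. By (a) and (\ref{comp}), $\hat y\xi$ lies in every $X^c$. On $\{\rho\ge4R\}$, equation (\ref{xi}) says that $\PP(\phi^\infty+\hat y\xi)=0$. This set contains $\RR_T$ for large $T$. \qed

From now on $\phi$ is this solution and $g=g_0+h$. We take $T$ so large that on $\RR_T$ the metric $g$ is close to $\eta$ and the right side of (\ref{princ}) is small. In particular $\partial\RR_T$ is spacelike for $g$.

\begin{Lem}\label{L6}
Let $\psi\in X^c$, $c>b$, solve $(\Box+\KK)\psi=0$ on $\RR_T$. Suppose that $\KK$ is admissible and that the principal part of $\Box+\KK$ is $g^{\alpha\beta}\partial_\alpha\partial_\beta$. Then $\psi=0$.
\end{Lem}
\pf By Lemma \ref{L3}, $\Box\psi\in Y^{c+\sigma}$. Existence in Lemma \ref{L2} at level $c+\sigma$ and uniqueness at level $c$ give $\psi\in X^{c+\sigma}$. Repeating this, $\psi$ lies in every $X^c$. So the energy
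\[
e(s)=\int_{\Sigma_s\cap\RR_T}\big(|\psi|^2+|\DD\psi|^2\big)
\]
decays faster than every exponential.

The operator $\Omega^2(\Box+\KK)$ has uniform coefficients. Since $\partial\RR_T$ is a spacelike past boundary, its flux has the favorable sign when we estimate towards the past. Hence $e(s)\le Ce^{C(s'-s)}e(s')$ for $s'>s$. Letting $s'\to\infty$ gives $e(s)=0$. \qed

By (\ref{diff}), Lemma \ref{L6} also shows that $\phi$ is the only small solution of $\PP(\phi)=0$ in $X^{c_0}$ on $\RR_T$.

\subsection{Proof of Theorem \ref{T1}}

We first recover the full equations. Take the divergence of both parts of $\PP(\phi)=0$. The contracted Bianchi identity and $\nabla^\mu\mathsf T_{\mu\nu}=F_\nu{}^\rho\nabla^\mu F_{\mu\rho}$ give
\[
\Box_g\Lambda=0,\qquad \Box_g\Upsilon_\nu+R_\nu{}^\rho\Upsilon_\rho=4F_\nu{}^\rho\partial_\rho\Lambda .
\]
This system is Lorentz covariant, and each term has two derivatives distributed over $g$, $\mathcal A$, $\Upsilon$ and $\Lambda$. So it has the form required in Lemma \ref{L6}. Moreover $(\Upsilon,\Lambda)\in S(w_{c_0})\subset X^{b+\sigma}$. Hence $\Upsilon=0$ and $\Lambda=0$, and $(g,F)$ solves (\ref{EM}) on $\RR_T\supset\{t\ge T\}$. If $E=0$, we omit the potential throughout and obtain a vacuum solution.

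We have $\phi_0+\phi\in S(\rho^{-1})$. On $\{t=T\}$ we have $\tau\sim\rho\sim r$ for large $r$. As $g$ is uniformly close to $\eta$, statement 1 and the decay in statement 2 follow.

For bounded $u$ we have $w_{c_0}\sim r^{-c_0}$, and $c_0\ge(1+a)/2$. This gives the expansions in statement 3. At order $r^{-1}$, only the terms of the curvature and of $F$ that are linear in $\phi_0$ and have all derivatives along $\ell\,\partial_u$ contribute. This gives (\ref{lim}).

It remains to prove completeness. Let $\zeta$ be an affinely parametrized, future directed causal geodesic, and let $\varepsilon=-g(\partial_t,\dot\zeta)\sim\dot t$. Then $\dot\varepsilon=-\frac12(\partial_tg)(\dot\zeta,\dot\zeta)$. By (\ref{der}),
\[
\partial_tg=\chi r^{-1}\partial_uH+O(\rho^{-1-\sigma}).
\]
Let a prime denote $d/dt$ along $\zeta$, and let $x'_\perp$ be the part of $x'$ tangent to the spheres. Causality gives $|x'|^2\le1+C/t$, that is,
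\[
u'^2+|x'_\perp|^2\le2u'+C/t .
\]
Since $H$ contains no factor $dv$, we have $|\partial_uH(\zeta',\zeta')|\lesssim\tau^{-a}(u'^2+|x'_\perp|^2)$. Hence
\[
|(\log\varepsilon)'|\lesssim t^{-1}\langle u\rangle^{-a}(2u'+C/t)+t^{-1-\sigma}.
\]
The function $\langle u\rangle^{-a}$ has a bounded primitive. An integration by parts shows that the right side has finite integral up to $t=\infty$. So $\dot t$ stays between two positive constants, and the affine parameter is unbounded. \qed

\subsection{Proof of Theorem \ref{T2}}

Now $b>1$. In the region $|t|\le r/4$, for large $r$, we have $\tau\sim\rho\sim r$ and $\phi\in S(r^{-b})$. Also $\Theta-\Theta^-\in S(r^{1-a})$. So (\ref{Hminus}) and $K^-=0$ give
\[
g=\eta+\frac{2M}r\,du^2+\mathcal L_V\eta+S(r^{-b}),\qquad F\in S(r^{-1-b}).
\]
The Cartesian components of $V$ depend only on $\omega$. Hence $\Psi(p)=p-V(p)$ is a diffeomorphism onto its image for large $r$, and
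\[
\Psi^*g=\eta+\frac{2M}r\,du^2+S(r^{-b}).
\]
The metric $\eta+\frac{2M}rdu^2$ is exactly Schwarzschild, in outgoing Eddington-Finkelstein coordinates. Its static slices are $t+2M\log(r-2M)=\text{const}$. On such a slice, in isotropic coordinates, $\Psi^*g$ and $\Psi^*F$ induce data with the fall-off stated in the theorem.

The image of this slice under $\Psi$ is, for large $r$, a graph $t=O(\log r)$ with slope $O(r^{-1})$. We join it to $\{t=T\}$ across a distant annulus $R_1\le r\le2R_1$, with slope $O(R_1^{-1}\log R_1)$. For large $R_1$ the result is a complete spacelike graph over $\mathbb R^3$. It lies in $\RR_T$ and below $\{t=T\}$ wherever it differs from that slice, once the constant is chosen sufficiently negative. It is a Cauchy surface for its future. Every future inextendible causal geodesic starting from it enters $\{t\ge T\}$, and so is future complete.

If $a>\frac32$, we take $b>\frac32$ and obtain strongly asymptotically flat data. \qed

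\section{Wave Experiments}\label{wave}

We now translate the theorems into statements about a detector, with the setup of \cite{Ch,BCY}. Uncharged test masses are initially at rest at a large distance $r$ in the direction $\omega$. By (\ref{lim}), the Jacobi equation for their transverse separation $x$ is, to leading order in $1/r$,
\[
\ddot x^A=\frac1{2r}\,\partial_uN_{AB}\,x^B .
\]
The masses return to rest, displaced by $\frac1{2r}D_{AB}x^B$, with $D$ as in (\ref{DF}).

Every smooth symmetric trace-free tensor on $S^2$ is a sum $\hat\nabla^2f+{}^*\hat\nabla^2f'$ of an electric and a magnetic part. It is electric exactly when its divergence is a gradient. In the next theorem, a spacetime means a future complete solution as in Theorem \ref{T1}.

\begin{The}\label{T3}
Let $D$ be a smooth symmetric trace-free 2-tensor on $S^2$.
\begin{enumerate}
\item There is a vacuum spacetime with memory $D$ whose initial data satisfy $\bar g-\delta=O_\infty(r^{-1})$ and $k=O_\infty(r^{-2})$. Its total radiated energy can be made arbitrarily small.
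\item Suppose that $D$ is electric and that $M+\frac14\dv\dv D>0$ on $S^2$. Then there is a vacuum spacetime with memory $D$ whose initial data are strongly asymptotically flat with mass $M$. In particular, for every $M>0$ there is one that radiates the energy $M$ and has zero memory in every direction.
\item For every $M>0$ there is an EM spacetime with strongly asymptotically flat data of mass $M$ that radiates all of this mass electromagnetically and has $N\equiv0$.
\end{enumerate}
\end{The}
\pf All data below have compact support in $u$, so we may take $a=2$. Fix $\kappa\in C_c^\infty((0,1))$ with $\int\kappa=1$, and put $N_0=L^{-1}\kappa(u/L)D$. Then
\[
\int N_0\,du=D,\qquad \FF_0:=\tfrac18\int|N_0|^2du=O(L^{-1}).
\]
Theorem \ref{T1} with $(N,E)=(N_0,0)$ and $L$ large gives statement 1.

For statement 2, put $\FF=M+\frac14\dv\dv D$ and choose $L$ so large that $\FF_0<\FF$. Take finitely many smooth symmetric trace-free tensors $U_i$ without a common zero, normalized so that $\sum|U_i|^2=1$. Take $\kappa_i\in C_c^\infty((-\infty,0))$ with disjoint supports, $\int\kappa_i=0$ and $\int\kappa_i^2=1$. Set
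\[
N=N_0+\sqrt{8(\FF-\FF_0)}\,\sum_i\kappa_i(u)U_i,\qquad E=0 .
\]
Then $\int N\,du=D$ and $\frac18\int|N|^2du=\FF$. Since $D$ is electric, (\ref{mem}) holds with $\bar\FF=M$. Theorem \ref{T2} applies.

For statement 3, take $N=0$ and $E=\sqrt M\sum_i\kappa_i(u)U_i$, where now the $U_i$ are 1-forms with $\sum|U_i|^2=1$. Then $D=0$, $\FF=M$ and $\int E\,du=0$. Theorem \ref{T2} applies again. \qed

Statement 1, with $D$ purely magnetic, gives exact vacuum solutions with finite, nonzero magnetic memory and no electric memory. So the absence of magnetic memory depends on fall-off conditions beyond $\bar g-\delta=O(r^{-1})$ and $k=O(r^{-2})$.

For data that obey (\ref{mem}) with $\bar\FF=M$, the memory is electric and $M+\frac14\dv\dv D=\FF\ge0$. Statement 2 shows that, apart from the borderline case where $\FF$ has a zero, these are the only restrictions on the pattern of permanent displacements.

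\begin{thebibliography}{99}
\bibitem{As} A. Ashtekar. Radiative degrees of freedom of the gravitational field in exact general relativity. J. Math. Phys. 22 (1981).
\bibitem{B1} L. Bieri. Answering the parity question for gravitational wave memory. arXiv:1811.09907.
\bibitem{B2} L. Bieri. New structures in gravitational radiation. arXiv:2010.07418.
\bibitem{B3} L. Bieri. Radiation and asymptotics for spacetimes with non-isotropic mass. arXiv:2304.00611.
\bibitem{BCY} L. Bieri, P. Chen, S.-T. Yau. Null asymptotics of solutions of the Einstein-Maxwell equations in general relativity and gravitational radiation. Adv. Theor. Math. Phys. 15 (2011).
\bibitem{BBM} H. Bondi, M. G. J. van der Burg, A. W. K. Metzner. Gravitational waves in general relativity VII. Proc. R. Soc. A 269 (1962).
\bibitem{vdB} M. G. J. van der Burg. Gravitational waves in general relativity X. Proc. R. Soc. A 310 (1969).
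\bibitem{Ch} D. Christodoulou. Nonlinear nature of gravitation and gravitational-wave experiments. Phys. Rev. Lett. 67 (1991).
\bibitem{CK} D. Christodoulou, S. Klainerman. The global nonlinear stability of the Minkowski space. Princeton University Press (1993).
\bibitem{CP} P. T. Chru\'sciel, T.-T. Paetz. Solutions of the vacuum Einstein equations with initial data on past null infinity. Class. Quantum Grav. 30 (2013).
\bibitem{DHR} M. Dafermos, G. Holzegel, I. Rodnianski. A scattering theory construction of dynamical vacuum black holes. arXiv:1306.5364.
\bibitem{Fr} H. Friedrich. On purely radiative space-times. Comm. Math. Phys. 103 (1986).
\bibitem{HVZ} D. Hilditch, J. A. Valiente Kroon, P. Zhao. Improved existence for the characteristic initial value problem with the conformal Einstein field equations. Gen. Relativ. Gravit. 52 (2020).
\bibitem{HV} P. Hintz, A. Vasy. Stability of Minkowski space and polyhomogeneity of the metric. Ann. PDE 6 (2020).
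\bibitem{Jo} F. John. Blow-up of solutions of nonlinear wave equations in three space dimensions. Manuscripta Math. 28 (1979).
\bibitem{KK} I. Kadar, L. Kehrberger. Scattering, polyhomogeneity and asymptotics for quasilinear wave equations from past to future null infinity. arXiv:2501.09814.
\bibitem{Ka} J. K\'ann\'ar. On the existence of $C^\infty$ solutions to the asymptotic characteristic initial value problem in general relativity. Proc. R. Soc. A 452 (1996).
\bibitem{LR} H. Lindblad, I. Rodnianski. The global stability of Minkowski space-time in harmonic gauge. Ann. of Math. 171 (2010).
\bibitem{LS} H. Lindblad, V. Schlue. Scattering from infinity for semilinear wave equations satisfying the null condition or the weak null condition. arXiv:1711.00822.
\bibitem{MS} M. Mars, G. S\'anchez-P\'erez. Asymptotic expansion of the metric at null infinity. arXiv:2602.05061.
\bibitem{Ri} H. Ringstr\"om. The Cauchy problem in general relativity. European Mathematical Society (2009).
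\bibitem{Sa} R. K. Sachs. Gravitational waves in general relativity VIII. Proc. R. Soc. A 270 (1962).
\bibitem{SW} G. Satishchandran, R. M. Wald. The asymptotic behavior of massless fields and the memory effect. arXiv:1901.05942.
\bibitem{Wa} F. Wang. Radiation field for Einstein vacuum equations with spacial dimension $n\ge4$. arXiv:1304.0407.
\bibitem{Wi} J. Winicour. Global aspects of radiation memory. Class. Quantum Grav. 31 (2014).
\bibitem{Yu} D. Yu. Modified wave operators for a scalar quasilinear wave equation satisfying the weak null condition. Comm. Math. Phys. 382 (2021).
\bibitem{Zi} N. Zipser. Solutions of the Einstein-Maxwell equations. Part II of L. Bieri, N. Zipser, Extensions of the stability theorem of the Minkowski space in general relativity. AMS/IP (2009).
\end{thebibliography}

\end{document}
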